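\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title{On the irreducibility of Bernoulli polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We describe the $p$-adic factorization of the Bernoulli polynomial $B_n(t)$ for certain primes $p>\sqrt n$. We deduce, unconditionally, that $B_n(t)$ is irreducible over ${\mathbb Q}$ for almost all even $n$, and that $B_n(t)/\big(t(t-\frac12)(t-1)\big)$ is irreducible for almost all odd $n$.
\end{abstract}
\maketitle

\section{Introduction}

It is an old problem to factor the Bernoulli polynomials $B_n(t)$ over ${\mathbb Q}$. For odd $n\geq 3$ they vanish at $0$, $\frac12$ and $1$, and Inkeri \cite{I} showed that no other rational number is a root of a Bernoulli polynomial. One expects that $B_n(t)$ becomes irreducible once these linear factors are removed. The only known exception is $B_{11}(t)$, where Brillhart \cite{B} found the factor $t^2-t-1$.

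Carlitz \cite{C} proved irreducibility for several families of even $n$, including $n=m(p-1)$ with $p$ an odd prime and $m\leq p$. Further results on irreducibility and on the degrees of the factors are due to McCarthy \cite{M} and Kimura \cite{K}. These irreducibility proofs rely on Eisenstein's criterion at a single prime, which seldom applies. For example, the integers $m(p-1)$ with $m\leq p$ have density zero by a theorem of Erd\H{o}s and Wagstaff \cite{EW}. Adelberg and Filaseta \cite{AF} proved irreducibility for a positive proportion of the higher-order polynomials $B_n^{(n)}(t)$, but we know of no published result of that kind for $B_n(t)$.

In this article we prove the expected statement for a set of $n$ of density one, for both parities (Theorem~\ref{main}). We do not prove it for every $n$. Our method uses many primes at once. When $p>\sqrt n$ and the residue $e$ of $n$ modulo $p-1$ is small, the Frobenius congruence $(t+a)^p\equiv t^p+a$ shows that the factorization of $B_n(t)$ over ${\mathbb Q}_p$ is governed by the roots of $B_e(t)$ modulo $p$. Large values of $e$ show that one factor of $B_n(t)$ has nearly full degree. This conclusion, applied to $B_e(t)$ for small values of $e$, then eliminates the other factors.

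The results are stated in Section 2, and the $p$-adic factorization is obtained in Section 3. Sections 4 and 5 treat the distribution of the residues $e$. In Section 6 we find the large factor by comparing the size of a Hankel determinant with its divisibility, a device familiar from Dwork's rationality criterion \cite{Dw}. Section 7 produces primes modulo which the large factor of $B_e(t)$ has no root, and Sections 8 and 9 show that almost every $n$ is related to many of these primes. There we truncate a second moment according to the number of prime factors, an idea that goes back to Erd\H{o}s's work on divisors (see \cite{EW,HT}). The proof is completed in Section 10, and Section 11 contains examples.

Besides classical facts about Bernoulli numbers and standard estimates of multiplicative number theory, we quote three results: the simplicity of the roots of $B_n(t)$ \cite{B,D2}, the bound of Duke, Friedlander and Iwaniec for bilinear forms with Kloosterman fractions \cite{DFI}, and the prime ideal theorem of Thorner and Zaman \cite{TZ}.

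{\bf Notation.} The letters $p$ and $\ell$ denote primes, and $\ord_p$ is normalized by $\ord_p p=1$. We write $(a,b)$ and $[a,b]$ for the greatest common divisor and least common multiple of two integers, $\varphi$ for Euler's function, and $\Omega(N)$ for the number of prime factors of $N$ counted with multiplicity. The letter $e$ always denotes an integer, and ${\bf e}(y)=\exp(2\pi iy)$. The parameter $x$ is large, and ``almost all $n\in(x,2x]$'' means all but $o(x)$ of them as $x\to\infty$.

\section{Statement of results}

The Bernoulli polynomials are defined by
\begin{equation}\label{gen}
\frac{z\exp(tz)}{\exp z-1}=\sum_{n=0}^\infty B_n(t)\frac{z^n}{n!}.
\end{equation}
Thus $B_n(t)=\sum_j\binom nj B_jt^{n-j}$, where $B_j=B_j(0)$, and
\begin{equation}\label{ident}
B_n'(t)=nB_{n-1}(t),\quad B_n(1-t)=(-1)^nB_n(t),\quad B_n(t+1)-B_n(t)=nt^{n-1}.
\end{equation}
By the von Staudt--Clausen theorem, $\ord_\ell B_j\geq-1$, and $B_j$ is $\ell$-integral unless $j$ is a positive multiple of $\ell-1$. For such $j$ and odd $\ell$ one has $\ell B_j\equiv-1\pmod\ell$. Kummer's congruence and the last identity in \eqref{ident} give
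\begin{equation}\label{kummer}
\frac{B_N(a)}{N}\equiv\frac{B_M(a)}{M}\pmod p\qquad(0\leq a<p)
\end{equation}
whenever $M,N\geq2$ and $N\equiv M\not\equiv0\pmod{p-1}$. Both sides are then $p$-integral.

The roots of $B_n(t)$ are simple. This is due to Brillhart \cite{B} for odd $n$ and to Dilcher \cite{D2} for even $n$. The discriminant $\Delta_n$ of $B_n(t)$ is therefore a nonzero rational number.

For $n\geq2$, let ${\mathcal A}_n$ be the set of algebraic numbers $\alpha\in{\mathbb C}$ with $|\alpha|\leq2n$ that satisfy $\ord_\ell\alpha\geq-2/(\ell-1)$ at all places above primes $\ell\leq n+1$ and are integral at all other finite places.

\begin{lemma}\label{size}
The roots of $B_m(t)$ lie in ${\mathcal A}_n$ for $m\leq n$. There is an absolute constant $C$ with the following property. If a rational number is a sum of at most $n^k$ terms, each a product of $k\geq1$ differences of elements of ${\mathcal A}_n$, then its numerator and denominator are at most $n^{Ck}$ in absolute value.
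\end{lemma}

\begin{proof}
Since $|B_j|\leq j!$, the coefficient of $t^{m-j}$ in $B_m(t)$ is at most $m^j$ in absolute value. Hence the roots have absolute value at most $2m$. The same coefficient has $\ell$-adic order at least $-j/(\ell-1)$ and is $\ell$-integral for $\ell>m+1$. This proves the first assertion. A number as in the second assertion has absolute value at most $n^k(4n)^k$, and its denominator is at most $\prod_{\ell\leq n+1}\ell^{2k/(\ell-1)}=n^{O(k)}$.
\end{proof}

Let $P_n(t)\in{\mathbb Q}[t]$ be a monic irreducible factor of $B_n(t)$ of largest degree, and write
\[ B_n(t)=P_n(t)S_n(t). \]
We first show that $S_n$ is usually of small degree.

\begin{theorem}\label{large}
For almost all $n\in(x,2x]$ one has $\deg S_n\leq(\log x)^{27}$.
\end{theorem}

Theorem~\ref{large} will be used twice, on different scales, to obtain our main result.

\begin{theorem}\label{main}
There is a set of positive integers of natural density one such that $B_n(t)$ is irreducible over ${\mathbb Q}$ for every even $n$ in the set, and $B_n(t)/\big(t(t-\frac12)(t-1)\big)$ is irreducible over ${\mathbb Q}$ for every odd $n$ in the set.
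\end{theorem}

\section{The $p$-adic factorization}

Let $e_p(n)$ be the least nonnegative residue of $n$ modulo $p-1$. We call $p$ {\it special\/} for $n$ if $e=e_p(n)$ satisfies
\begin{equation}\label{special}
e\geq3\quad\text{and}\quad 2ep<n<p^2.
\end{equation}
Assume this throughout the section. Then $e<p/2$, so $B_e(t)\in{\mathbb Z}_p[t]$. For $0\leq a<p$, let $\mu_a\geq0$ be the multiplicity of $a$ as a root of $B_e(t)$ modulo $p$. Then
\begin{equation}\label{mu}
\sum_a\mu_a\leq e\quad\text{and}\quad\sum_a\max\{\mu_a-1,0\}\leq\ord_p\Delta_e.
\end{equation}
The second inequality holds because the corank modulo $p$ of the Sylvester matrix of $B_e(t)$ and $B_e'(t)$ is the degree of their greatest common divisor modulo $p$.

\begin{proposition}\label{local}
There is a factorization
\[ pB_n(t)=f_\infty(t)\prod_{a=0}^{p-1}f_a(t) \]
in ${\mathbb Z}_p[t]$ in which $f_\infty$ is irreducible over ${\mathbb Q}_p$ of degree $n-ep$, and $f_a$ is monic and congruent to $(t-a)^e$ modulo $p$. If $\mu_a<e/2$, then $f_a$ has an irreducible factor of degree $e-\mu_a$ over ${\mathbb Q}_p$.
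\end{proposition}

\begin{proof}
Write $n=mp+r$ with $0\leq r<p$. By \eqref{special} we have $e<m<p$. Since $m+r\equiv e\pmod{p-1}$ and $e<m+r\leq2p-2$, we get $m+r=p-1+e$. In particular $r\geq e$.

Put $f(t)=pB_n(t)$ and $T_s(t)=\sum_{a=0}^{p-1}(t+a)^s$. The sum $\sum_aa^j$ is congruent to $-1$ when $j$ is a positive multiple of $p-1$, and to $0$ otherwise. It follows from the von Staudt--Clausen theorem that $f\equiv T_n\pmod p$. It also follows that $T_{p-1}\equiv-1$ and that $T_s\equiv0$ for all other $s\leq2p-3$, because $p$ divides $\binom{s}{p-1}$ for $p\leq s\leq 2p-3$. Now $(t+a)^p\equiv(t^p-t)+(t+a)$, so
\begin{equation}\label{frob}
f(t)\equiv\sum_{i=0}^m\binom mi(t^p-t)^i\,T_{m+r-i}(t)\equiv-\binom me(t^p-t)^e\pmod p.
\end{equation}
The coefficient $\binom me$ is a unit. Hensel's lemma gives the factorization, with $f_\infty$ congruent to a nonzero constant modulo $p$. The leading coefficient of $f_\infty$ is $p$, so its reciprocal polynomial is Eisenstein.

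Write $f(a+t)=\sum_jc_jt^j$, so that $c_j=p\binom njB_{n-j}(a)$. By \eqref{frob}, $c_e$ is a unit and $p\mid c_j$ for $j<e$. For $j\leq e-2$, the numbers $\binom nj\equiv\binom rj$ and $n-j\equiv r-j$ are units. By \eqref{kummer}, $c_j/p$ is then congruent to a unit times $B_{e-j}(a)$. Moreover, by \eqref{ident}, $\mu_a$ is the least $j$ for which $B_{e-j}(a)$ is a unit.

Suppose that $\mu_a<e/2$. Then $\mu_a\leq e-2$, so $\ord_pc_j\geq2$ for $j<\mu_a$ and $\ord_pc_{\mu_a}=1$. The line through $(\mu_a,1)$ and $(e,0)$ has height $e/(e-\mu_a)<2$ at the origin. The segment joining these two points is therefore a side of the Newton polygon. It has length $e-\mu_a$ and slope $-1/(e-\mu_a)$, so it corresponds to an irreducible factor of $f_a$.
\end{proof}

\begin{corollary}\label{divisor}
We have $\deg S_n\leq ep$. Every monic divisor $Q\in{\mathbb Q}[t]$ of $S_n$ lies in ${\mathbb Z}_p[t]$ and satisfies
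\[ Q(t)\equiv\prod_{a=0}^{p-1}(t-a)^{s_a}\pmod p, \]
where, for each $a$, either $s_a\leq\mu_a$ or $e-\mu_a\leq s_a\leq e$.
\end{corollary}

\begin{proof}
Since $\deg f_\infty>n/2$, the irreducible rational factor divisible by $f_\infty$ is $P_n$. Hence $Q$ divides $\prod_af_a$, and $0\leq s_a\leq e$. The last assertion is automatic if $\mu_a\geq e/2$, and follows from Proposition~\ref{local} otherwise.
\end{proof}

\section{Pairs of congruences}

For the rest of the paper put
\[ {\mathcal P}=\{p\mid x^{0.501}<p\leq x^{0.502}\},\qquad\sigma=\sum_{p\in{\mathcal P}}\frac1{p-1}=\log\frac{502}{501}+o(1). \]
If $n\in(x,2x]$, $p\in{\mathcal P}$ and $3\leq e_p(n)\leq2x^{2/5}$, then $p$ is special for $n$.

Fix a smooth function $\psi\geq0$ supported in $[\frac12,3]$ with $\psi\geq1$ on $[1,2]$. For a function $F$ on the integers set
\[ \langle F\rangle=\Big(x\int\psi\Big)^{-1}\sum_n\psi(n/x)F(n). \]
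Let $\chi_{e,q}$ be the characteristic function of the class $e$ modulo $q$. Comparing a sum with an integral gives
\begin{equation}\label{first}
\langle\chi_{e,q}\rangle=1/q+O(1/x).
\end{equation}
We need the analogous formula for two moduli whose product exceeds $x$. This holds on average, by the following result \cite[Theorem 2]{DFI}. Let $(\alpha_u)$ and $(\beta_v)$ be complex sequences supported in $(U,2U]$ and $(V,2V]$, and let $a$ be a nonzero integer. Then for every $\epsilon>0$
\begin{equation}\label{dfi}
\sum_{(u,v)=1}\alpha_u\beta_v\,{\bf e}(a\bar u/v)\ll_\epsilon\|\alpha\|_2\|\beta\|_2\,(|a|+UV)^{3/8}(U+V)^{11/48+\epsilon},
\end{equation}
where $\bar u$ is an inverse of $u$ modulo $v$.

\begin{lemma}\label{pairs}
Let $e\neq e'$ be positive integers not exceeding $2x^{2/5}$. Let $(\alpha_q)$ and $(\beta_q)$ be supported in $[x^{1/2},x^{0.5021}]$ and bounded by $1$ in absolute value. Then
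\[ \sum_{q,q'}\alpha_q\beta_{q'}\langle\chi_{e,q}\chi_{e',q'}\rangle=\sum_{(q,q')\mid e-e'}\frac{\alpha_q\beta_{q'}}{[q,q']}+O(x^{-1/200}). \]
\end{lemma}

\begin{proof}
The two congruences are compatible exactly when $g=(q,q')$ divides $e'-e$. This leaves $O(x^\epsilon)$ values of $g$. Fix one of them, write $q=gu$, $q'=gv$ and $e'-e=gc$, and restrict $u$ and $v$ to intervals $(U,2U]$ and $(V,2V]$. The common solutions are $n=e+guk$ with $k\equiv c\bar u\pmod v$. By Poisson summation, the sum of $\psi(n/x)$ over these $n$ equals
\begin{equation}\label{poisson}
\sum_{h\in{\mathbb Z}}{\bf e}(hc\bar u/v)\int\psi\Big(\frac{e+guvs}x\Big){\bf e}(-hs)\,ds.
\end{equation}
The term $h=0$ gives the main term.

Put $S=x/(gUV)$. The function $\psi((e+guvs)/x)$ of $s$ is supported in $[S/16,3S]$, and its $j$-th derivative is $O_j(S^{-j})$. Integration by parts shows that the terms with $|h|>x^\epsilon/S$ contribute $O(x^{-10})$ to \eqref{poisson}. If some $h\neq0$ remains, then $gUV\geq x^{1-\epsilon}$. Since $g^2UV\leq x^{1.0042}$, we then have $g,|h|\leq x^{0.005}$ for small $\epsilon$, and hence $|hc|\leq UV$.

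By Mellin inversion, $\psi(e/x+y)=\int\tilde\psi(\xi)y^{i\xi}\,d\xi$ for $y>0$, with $\int|\tilde\psi|\ll1$ uniformly in $e$ and $x$. Taking $y=guvs/x$ separates the variables $u$ and $v$. We apply \eqref{dfi} for fixed $h$, $s$ and $\xi$. There are $O(x^\epsilon/S)$ values of $h$, and $s$ lies in an interval of length $O(S)$. After summation over $u$ and $v$, the remaining terms therefore contribute
\[ \ll x^{2\epsilon}(UV)^{7/8}(U+V)^{11/48}\ll x^{2\epsilon+0.5021\cdot95/48}\ll x^{0.994}. \]
Summing over $g$, $U$ and $V$ and dividing by $x\int\psi$ gives the lemma.
\end{proof}

\section{Distribution of the residues, part 1}

Call a pair $(e,p)$, with $3\leq e\leq 2x^{2/5}$ and $p\in{\mathcal P}$, {\it degenerate\/} if $\ord_p\Delta_e>e^{4/5}$. By Lemma~\ref{size}, the numerator of $\Delta_e$ is at most $\exp(O(e^2\log e))$. Each $e$ therefore belongs to $O(e^{6/5}\log e)$ degenerate pairs.

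Let $E=2^j$ with $(\log x)^{20}\leq E\leq x^{2/5}$. We divide the integers in $(E,2E]$ into {\it blocks\/} of $L=2^{\lfloor j/2\rfloor}$ consecutive integers. A block $I$ is {\it good\/} for $n$ if there are at least $\sigma L/3$ primes $p\in{\mathcal P}$ such that $e_p(n)\in I$ and $(e_p(n),p)$ is not degenerate.

\begin{proposition}\label{blocks}
Almost all $n\in(x,2x]$ have the following property. For every such $E$, the proportion of blocks in $(E,2E]$ that are not good for $n$ is at most $1/\log x$.
\end{proposition}

\begin{proof}
Fix a block $I$ and put $Y=\sum_{e\in I}\sum_{p\in{\mathcal P}}\chi_{e,p-1}$. By \eqref{first} we have $\langle Y\rangle=\sigma L+O(Lx^{-0.49})$.

Consider $\langle Y^2\rangle$. For any $g\geq1$, the number of ordered pairs $e\neq e'$ in $I$ with $g\mid e-e'$ is at most $L^2/g$. By Lemma~\ref{pairs}, the terms with $e\neq e'$ contribute at most $\sigma^2L^2+O(L^2x^{-1/200})$. In a term with $e=e'$, the integer $n-e$ is a positive multiple of $[p-1,p'-1]$ not exceeding $3x$. These terms contribute
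\[ \ll L\sum_{q,q'\leq x}\frac1{[q,q']}\ll L(\log x)^3. \]
Since $L\gg(\log x)^{10}$, we obtain
\[ \langle(Y-\sigma L)^2\rangle\ll L^2(\log x)^{-7}. \]
The part $Y_0$ of $Y$ that comes from degenerate pairs satisfies
\[ \langle Y_0\rangle\ll LE^{6/5}(\log x)x^{-0.501}\ll Lx^{-0.02}. \]
By the inequalities of Chebyshev and Markov, $I$ is good for all but $O(x(\log x)^{-7})$ integers $n\in(x,2x]$. The asserted property thus fails at a given $E$ for $O(x(\log x)^{-6})$ integers $n$. There are $O(\log x)$ values of $E$.
\end{proof}

\section{Proof of Theorem \ref{large}}

Let $n$ have the property in Proposition~\ref{blocks} and put $d=\deg S_n$. The smallest value of $E$ provides a special prime $p\in{\mathcal P}$ with $e_p(n)\leq4(\log x)^{20}$. Corollary~\ref{divisor} then gives
\begin{equation}\label{crude}
d\leq x^{0.503}.
\end{equation}
For a special prime $p$, let $\nu_p$ be the number of distinct roots of $S_n$ modulo $p$. We show that $\nu_p$ is nearly determined by $d$ and $e_p(n)$.

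\begin{lemma}\label{distinct}
Let $p\in{\mathcal P}$ be special for $n$, put $e=e_p(n)$, and suppose that $e\leq 2x^{2/5}$ and that $(e,p)$ is not degenerate. Let $\rho$ be the least nonnegative residue of $d$ modulo $e$. If $e$ is sufficiently large, $d\leq e^{4/3}$ and $0<\rho\leq e/2$, then
\[ \nu_p=\rho+O(e^{4/5}). \]
\end{lemma}

\begin{proof}
Apply Corollary~\ref{divisor} to $Q=S_n$. Let $A$ be the set of $a$ with $s_a>\mu_a$, and let $k=|A|$. By \eqref{mu} we have $\mu_a\leq1+e^{4/5}<e/2$ for all $a$. Thus $s_a>e/2$ for $a\in A$, and $k\leq2e^{1/3}$. Put
\[ u=\sum_{a\in A}(e-s_a),\qquad v=\sum_{a\notin A}s_a. \]
Corollary~\ref{divisor} and \eqref{mu} give $0\leq u\leq k+e^{4/5}$ and $0\leq v\leq e$. Since $d=ke-u+v$, we have $v\equiv\rho+u\pmod e$. As $0<\rho+u<e$, this forces $v=\rho+u$. Finally, by \eqref{mu}, the number of $a\notin A$ with $s_a>0$ lies between $v-e^{4/5}$ and $v$. Adding $k$ to this number gives $\nu_p$.
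\end{proof}

Let $\alpha_1,\dots,\alpha_d$ be the roots of $S_n$ and put $\tau_j=\sum_i\alpha_i^j$. For $2\leq K\leq d$, the Cauchy--Binet formula gives
\[ H_K:=\det(\tau_{i+j})_{0\leq i,j<K}=\sum_{i_1<\dots<i_K}\ \prod_{r<s}(\alpha_{i_r}-\alpha_{i_s})^2. \]
By Lemma~\ref{size}, the numerator of $H_K$ is at most $n^{CK^2}$ in absolute value.

\begin{lemma}\label{hankel}
If $p$ is special for $n$, then $\ord_pH_K\geq K-\nu_p$. If $K=\nu_p$, then $H_K\neq0$.
\end{lemma}

\begin{proof}
The $\tau_j$ are $p$-integral and $\tau_j\equiv\sum_as_aa^j\pmod p$. Modulo $p$, the matrix $(\tau_{i+j})$ is therefore $V\,{\rm diag}(s_a)\,V^{T}$, where $V=(a^i)$ is the $K\times\nu_p$ Vandermonde matrix of the residues $a$ with $s_a>0$. Its rank is at most $\nu_p$, which gives the first assertion. Since $s_a\leq e<p$, it is invertible when $K=\nu_p$.
\end{proof}

Suppose now that $d>(\log x)^{27}$. Let $E$ be the least power of $2$ with $E\geq d^{3/4}$, and let $J$ be a large constant. By \eqref{crude}, Proposition~\ref{blocks} applies to $E'=2^jE$ for $0\leq j<J$ when $x$ is large.

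Let $[\kappa_1,\kappa_2]$ be one of the intervals $[\frac1{20},\frac1{10}]$ and $[\frac14,\frac13]$. For each integer $k$ with $d/(2E')\leq k\leq2d/(3E')$, put
\[ I_k=\Big[\frac{d-\kappa_2E}k,\ \frac{d-\kappa_1E}k\Big]\subseteq(E',2E']. \]
Division of $d$ by an integer $e\in I_k$ gives quotient $k$ and remainder in $[\kappa_1E,\kappa_2E]$. In particular, no integer lies in two of the $I_k$. There are at least $d/(7E')$ values of $k$, and each $I_k$ has length at least $3EE'/(40d)\gg E^{2/3}$. The total length is thus at least $E/100$.

The blocks in $(E',2E']$ have length $O_J(E^{1/2})$, and those that are not good have total length $o(E)$. The good blocks contained in the $I_k$ therefore have total length at least $E/200$. They supply at least $\sigma E/600$ special primes $p\in{\mathcal P}$ with $e_p(n)\in(E',2E']$. By Lemma~\ref{distinct}, these primes satisfy
\[ (\kappa_1-o(1))E\leq\nu_p\leq(\kappa_2+o(1))E. \]

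Using the interval $[\frac14,\frac13]$ and Lemma~\ref{hankel}, we find $K\in[E/5,E/2]$ with $H_K\neq0$. Using the interval $[\frac1{20},\frac1{10}]$ for all $j<J$, we find at least $J\sigma E/600$ distinct special primes $p\in{\mathcal P}$ with $\nu_p\leq E/9$. Lemma~\ref{hankel} now gives
\[ \frac{J\sigma E}{600}\Big(\frac E5-\frac E9\Big)\frac{\log x}2\leq CK^2\log n\leq CE^2\log 2x. \]
This is impossible if $J$ is a sufficiently large absolute constant, and Theorem~\ref{large} follows.

\section{Primes without roots}

From now on we put
\[ \lambda=\log\log x,\qquad E=(\log x)^{0.45},\qquad D=\lambda^{27}. \]
Let ${\mathcal E}$ be the set of integers $e\in(E,2E]$ with $\deg S_e\leq D$. By Theorem~\ref{large}, applied with $E$ in place of $x$, the set ${\mathcal E}$ contains all but $o(E)$ of the integers in $(E,2E]$. For $e\in{\mathcal E}$, let ${\mathcal P}_e$ be the set of $p\in{\mathcal P}$ such that $\ord_p\Delta_e=0$ and $P_e(t)$ has no root in ${\mathbb F}_p$. Put $\sigma_e=\sum_{p\in{\mathcal P}_e}1/(p-1)$.

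We use the following case of \cite[Theorem 1.1]{TZ}. Let $F$ be a number field of degree $m>1$ and discriminant $d_F$, and put $Q_F=|d_F|m^m$. There are absolute constants $c_1,c_2>0$ such that, for $y\geq Q_F^{c_1}$, the number of prime ideals of $F$ of norm at most $y$ is
\begin{equation}\label{pit}
\big(\Li(y)-\Li(y^\beta)\big)\bigg(1+O\Big(\exp\Big(-\frac{c_2\log y}{\log Q_F}\Big)+\exp\Big(-\sqrt{\frac{c_2\log y}m}\Big)\Big)\bigg).
\end{equation}
Here $\beta$ is the exceptional real zero of the zeta function of $F$, and the term $\Li(y^\beta)$ is absent if there is no such zero. We only need an upper bound, so this term does no harm.

\begin{lemma}\label{rootless}
For large $x$ we have $\sigma_e\geq\sigma/3$ for all $e\in{\mathcal E}$.
\end{lemma}

\begin{proof}
Let $F={\mathbb Q}[t]/(P_e)$. The primitive integral multiple of $P_e$ has leading coefficient dividing $\prod_{\ell\leq e+1}\ell\leq4^{e+1}$, and its roots have absolute value at most $2e$. Its discriminant is a multiple of $d_F$. Hence
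\[ \log Q_F\ll e^2\log e\ll(\log x)^{0.91}. \]
The relative error in \eqref{pit} therefore tends to $0$, uniformly for $e\in{\mathcal E}$ and $y\geq x^{1/2}$.

Only $O(e^3)$ primes $p\in{\mathcal P}$ have $\ord_p\Delta_e>0$. They contribute $o(1)$ to $\sigma$, and we omit them. For the other $p\in{\mathcal P}$, the number $r_p$ of roots of $P_e$ in ${\mathbb F}_p$ equals the number of prime ideals of $F$ of norm $p$. Since $\Li(y^\beta)$ is increasing, partial summation in \eqref{pit} gives
\begin{equation}\label{mean}
\sum_p\frac{r_p}{p-1}\leq\sigma+o(1).
\end{equation}

The polynomial $P_e$ is the only monic irreducible factor of $B_e(t)$ of degree greater than $e/2$. By \eqref{ident} we have $P_e(1-t)=\pm P_e(t)$, and the sign is positive because $P_e(\frac12)\neq0$. If $\frac12$ were a root of $P_e$ modulo $p$, it would be a double root, contrary to $\ord_p\Delta_e=0$. The involution $a\mapsto1-a$ thus has no fixed point among the roots, and $r_p$ is even. By \eqref{mean}, the primes with $r_p>0$ contribute at most $\sigma/2+o(1)$ to $\sigma$.
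\end{proof}

\section{Shifted prime divisors}

Let $R(N)$ be the number of $p\in{\mathcal P}$ with $p-1\mid N$. The second moment of $R$ is too large for our purpose, so we discard some integers. Call $N$ {\it typical\/} if $1\leq N\leq3x$ and $|\Omega(N)-2\lambda|\leq0.02\lambda$.

\begin{lemma}\label{shifted}
{\bf (a).} The sum of $R(N)$ over the positive integers $N\leq3x$ that are not typical is $o(x)$.\\
{\bf (b).} The sum of $R(N)$ over any set of typical $N$ is $O(x)$, and the number of typical $N$ is $O(x(\log x)^{-0.3})$.\\
{\bf (c).} The sum of $R(N)^2$ over the typical $N$ is $O(x(\log x)^{0.41})$.
\end{lemma}

\begin{proof}
If $N=k(p-1)$ is not typical, then $\Omega(k)$ or $\Omega(p-1)$ differs from $\lambda$ by more than $0.01\lambda$. The normal order of $\Omega(p-1)$ is $\log\log p$ (Erd\H{o}s \cite{E}), so the primes for which the second alternative holds contribute $o(1)$ to $\sigma$. For each $p\in{\mathcal P}$, the Hardy--Ramanujan theorem shows that the first alternative holds for $o(x/p)$ integers $k\leq3x/(p-1)$. This proves (a).

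We have $\sum_{N\leq3x}R(N)\leq3\sigma x$. We also have the standard estimate
\[ \sum_{N\leq3x}(3/2)^{\Omega(N)}\ll x(\log x)^{1/2} \]
(see \cite[Chapter 0]{HT}). Since $1.98\log(3/2)>0.8$, this proves (b).

For typical $N$ we have $2^{\Omega(N)}\leq(\log x)^{1.401}$. In view of (b), part (c) will follow from
\begin{equation}\label{second}
\sum_{\substack{p,p'\in{\mathcal P}\\ p\neq p'}}\ \sum_{\substack{N\leq3x\\ [p-1,p'-1]\mid N}}2^{-\Omega(N)}\ll\frac{x\lambda^3}{\log x}.
\end{equation}
Write $p-1=ga$, $p'-1=gb$ and $N=gabc$, with $(a,b)=1$ and $a\neq b$. Both $ac$ and $bc$ are at most $4x^{0.499}$. Hence $G=3x/(abc)$ is at least $z=x^{0.001}$.

Fix $a$, $b$ and $c$. Let ${\mathcal L}$ be the set of primes $\ell$ with $5\leq\ell\leq z$ that do not divide $ab(a-b)$, and let ${\mathcal S}$ be a subset of ${\mathcal L}$. Suppose that $ga+1$ and $gb+1$ lie in ${\mathcal P}$ and that $g$ has no prime factor in ${\mathcal S}$. Then $g$ avoids three classes modulo each $\ell\in{\mathcal S}$ and two classes modulo each $\ell\in{\mathcal L}\setminus{\mathcal S}$. By Brun's sieve \cite[Theorem 2.2]{HR}, the number of such $g\leq G$ is
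\[ \ll G\prod_{\ell\in{\mathcal S}}\Big(1-\frac3\ell\Big)\prod_{\ell\in{\mathcal L}\setminus{\mathcal S}}\Big(1-\frac2\ell\Big), \]
with an absolute constant. A given $g$ has no prime factor in ${\mathcal S}$ for a proportion at least $2^{-\Omega(g)}$ of the subsets ${\mathcal S}$. Averaging over ${\mathcal S}$ gives
\[ \sum_{\substack{g\leq G\\ ga+1,\,gb+1\in{\mathcal P}}}2^{-\Omega(g)}\ll G\prod_{\ell\in{\mathcal L}}\Big(1-\frac5{2\ell}\Big)\ll\frac{x\lambda^3}{abc\,(\log x)^{5/2}}. \]
Multiply by $2^{-\Omega(abc)}$ and sum over $a,b,c\leq x$. Since $\sum_{a\leq x}2^{-\Omega(a)}/a\ll(\log x)^{1/2}$, we obtain \eqref{second}.
\end{proof}

\section{Distribution of the residues, part 2}

We say that $e\in{\mathcal E}$ is {\it attached\/} to $n$ if at least $(\log x)^{0.1}$ primes $p\in{\mathcal P}_e$ satisfy $e_p(n)=e$.

\begin{proposition}\label{attached}
For almost all $n\in(x,2x]$, at least $(\log x)^{0.02}$ elements of ${\mathcal E}$ are attached to $n$.
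\end{proposition}

\begin{proof}
We have no information about the distribution of ${\mathcal P}_e$ in residue classes, so we first remove the influence of small moduli. Fix a large integer $w$, put $W=w!$, and fix a class $b$ modulo $W$. Terms $o(\cdot)$ in this proof may depend on $w$, but constants implied by $O(\cdot)$ and $\ll$ do not.

Let ${\mathcal E}_b$ be the set of $e\in{\mathcal E}$ with $e\equiv b\pmod W$. For $e\in{\mathcal E}_b$ put
\[ Z_e=\sum_{p\in{\mathcal P}_e}\frac{\chi_{e,[p-1,W]}}{(p-1,W)}. \]
This function is supported on the class $b$ modulo $W$, and $Z_e(n)$ is at most the number of $p\in{\mathcal P}_e$ with $e_p(n)=e$. By \eqref{first} we have $\langle Z_e\rangle=\sigma_e/W+o(1)$.

Define $Z_e^*(n)=Z_e(n)$ if $n-e$ is typical and $e$ is attached to $n$, and $Z_e^*(n)=0$ otherwise. If $e$ is not attached to $n$, then $Z_e(n)\leq(\log x)^{0.1}$. Lemma~\ref{shifted} therefore gives, uniformly in $e$,
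\begin{equation}\label{trunc}
\langle Z_e-Z_e^*\rangle=o(1)\quad\text{and}\quad\langle(Z_e^*)^2\rangle\ll(\log x)^{0.41}.
\end{equation}
Put $Z^*=\sum_{e\in{\mathcal E}_b}Z_e^*$ and $M=\sum_{e\in{\mathcal E}_b}\sigma_e$. By Lemma~\ref{rootless} and \eqref{trunc},
\begin{equation}\label{meanZ}
\frac{\sigma E}{4W}\leq M\leq E\quad\text{and}\quad\langle Z^*\rangle=\frac MW+o(E).
\end{equation}

We next bound the second moment. Write $g=(p-1,p'-1)$. The greatest common divisor of $[p-1,W]$ and $[p'-1,W]$ is $[g,W]$. Each integer equals $[p-1,W]$ for at most $W$ primes $p$. For $e\neq e'$ in ${\mathcal E}_b$, Lemma~\ref{pairs} thus gives
\[ \langle Z_eZ_{e'}\rangle=\frac1{W^2}\sum_{\substack{p\in{\mathcal P}_e,\ p'\in{\mathcal P}_{e'}\\ [g,W]\mid e-e'}}\frac{[g,W]}{(p-1)(p'-1)}+o(1). \]
Sum this over $e\neq e'$. The terms with $g\mid W$ contribute at most $M^2/W$. In the other terms $w<g\leq E$. For each such $g$ there are $O(E^2/(W[g,W]))$ admissible pairs $e\neq e'$. By the Brun--Titchmarsh inequality, the sum of $1/(p-1)$ over $p\in{\mathcal P}$ with $p\equiv1\pmod g$ is $O(1/\varphi(g))$. These terms therefore contribute
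\[ \ll\frac{E^2}{W^3}\sum_{g>w}\frac1{\varphi(g)^2}\ll\frac{E^2}{W^3w}. \]
We have $0\leq Z_e^*\leq Z_e$. By \eqref{trunc}, the terms with $e=e'$ contribute $O(E(\log x)^{0.41})=o(E^2)$ to $\langle(Z^*)^2\rangle$. Together with \eqref{meanZ}, this gives
\[ \langle\chi_{b,W}\,(Z^*-M)^2\rangle\leq O\Big(\frac{E^2}{W^3w}\Big)+o(E^2). \]
Hence $Z^*(n)\geq M/2$ for all but $O(x/(Ww))+o(x)$ integers $n\in(x,2x]$ in the class $b$.

By \eqref{trunc}, we also have $\sum_eZ_e^*(n)^2\leq E(\log x)^{0.42}$ for almost all $n$. When both inequalities hold, the Cauchy--Schwarz inequality shows that the number of $e$ with $Z_e^*(n)>0$ is at least
\[ \frac{M^2}{4E(\log x)^{0.42}}\geq\frac{\sigma^2}{64W^2}(\log x)^{0.03}. \]
This exceeds $(\log x)^{0.02}$ for large $x$. Summing over $b$, we find that the proposition fails for $O(x/w)+o(x)$ integers $n$. Since $w$ is arbitrary, this completes the proof.
\end{proof}

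\section{Proof of Theorem \ref{main}}

Let $x$ be large, and let $n\in(x,2x]$ satisfy the conclusions of Theorem~\ref{large} and Proposition~\ref{attached}. We show that $S_n=1$ if $n$ is even and that $S_n=t(t-\frac12)(t-1)$ if $n$ is odd. Since almost all $n\in(x,2x]$ satisfy these conditions, this will prove the theorem.

Let $Q$ be a monic irreducible factor of $S_n$ and put $d=\deg Q$, so that $d\leq(\log x)^{27}$.

\begin{lemma}\label{common}
The polynomial $Q$ divides $S_e$ for every $e$ attached to $n$.
\end{lemma}

\begin{proof}
Let $e$ be attached to $n$, and let $p\in{\mathcal P}_e$ satisfy $e_p(n)=e$. Then $p$ is special for $n$. The roots of $B_e(t)$ in ${\mathbb F}_p$ are simple, and they are roots of $S_e$. Thus $\mu_a\leq1$ for all $a$ and $\sum_a\mu_a\leq D$. Apply Corollary~\ref{divisor} to $Q$, and let $k$ be the number of $a$ with $s_a>\mu_a$. Then
\[ |d-ke|\leq D. \]

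Suppose that $d>D$. Then every $e$ attached to $n$ divides one of the positive integers in $[d-D,d+D]$. By the divisor bound, these integers have only $(\log x)^{o(1)}$ divisors in all. This contradicts Proposition~\ref{attached}. Hence $d\leq D<e-1$, and so $k=0$. It follows that $Q$ and $S_e$ have a common root modulo $p$.

For a fixed $e$, this holds for at least $(\log x)^{0.1}$ primes $p>x^{1/2}$. All of them divide the numerator of the resultant of $Q$ and $S_e$. By Lemma~\ref{size}, that numerator is at most $n^{CD^2}$ in absolute value. Since $D^2=o((\log x)^{0.1})$, the resultant is zero.
\end{proof}

Let $\alpha$ be a complex root of $Q$. By Lemmas~\ref{size} and~\ref{common} we have $d\leq D$ and $|\alpha|\leq4E$. We locate $\alpha$ by the classical approximation of $B_n(t)$ by a cosine (see \cite{D1}). Apply Cauchy's formula to \eqref{gen} and move the contour to $|z|=3\pi$, crossing the poles at $\pm2\pi i$. This gives, uniformly for $t\in{\mathbb C}$,
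\[ -\frac{(2\pi)^n}{2\,n!}B_n(t)=\cos\Big(2\pi t-\frac{\pi n}2\Big)+O\big((2/3)^n\exp(3\pi|t|)\big). \]
There is therefore a zero $c$ of this cosine with $|\alpha-c|\ll\exp(-n/3)$. The number $c$ is an odd multiple of $\frac14$ if $n$ is even, and a multiple of $\frac12$ if $n$ is odd. In both cases $c\in{\mathcal A}_n$. The rational number $Q(c)$ is $O(\exp(-n/3)(4n)^D)$, and by Lemma~\ref{size} its denominator is at most $n^{CD}$. Hence $Q(c)=0$, and $Q=t-c$.

Suppose that $n$ is even. The coefficients of the monic polynomial $B_n(t)$ have $2$-adic order at least $-1$, so the same is true of its roots. But $\ord_2c=-2$. Thus no factor $Q$ exists, and $S_n=1$.

Suppose that $n$ is odd. Then $B_n(t)$ vanishes at $0$, $\frac12$ and $1$. The last identity in \eqref{ident} shows that it is positive at every multiple of $\frac12$ greater than $1$. By symmetry, it is negative at every negative multiple of $\frac12$. Thus $c\in\{0,\frac12,1\}$. The roots of $B_n(t)$ are simple and $\deg P_n>1$, so $S_n=t(t-\frac12)(t-1)$. This proves Theorem~\ref{main}.

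\section{Examples}

We illustrate the two local situations used in Section 10. Take $p=11$ and $n=94$. Then $e=4$ and $p$ is special for $n$. The polynomial
\[ B_4(t)=(t^2-t)^2-\tfrac1{30} \]
has no root modulo $11$, because $30$ is not a square modulo $11$. By Proposition~\ref{local}, $B_{94}(t)$ is the product over ${\mathbb Q}_{11}$ of an irreducible polynomial of degree $50$ and eleven irreducible quartics. Every rational factor of $S_{94}$ therefore has degree divisible by $4$.

Now take $p=11$ and $n=73$, so that $e=3$. Since $B_3(t)=t(t-\frac12)(t-1)$, we have $\mu_a=1$ for $a=0,1,6$ and $\mu_a=0$ otherwise. Over ${\mathbb Q}_{11}$, the polynomial $B_{73}(t)$ has one irreducible factor of degree $40$, eight of degree $3$, three of degree $2$ and three of degree $1$. The linear factors are the three rational ones.

Sections 3, 6 and 10 apply to an individual large $n$ once the required special primes are known to exist. We have obtained those primes only by averaging over $n$, and the question whether $B_{11}(t)$ is the sole exception remains open.

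\end{document}
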